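\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{T}{Theorem}[section]
\newtheorem{Pro}[T]{Proposition}
\newtheorem{Le}[T]{Lemma}
\newtheorem{Co}[T]{Corollary}
\newtheorem{Defi}[T]{Definition}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb{R}}
\newcommand{\cL}{\mathbb{L}}
\newcommand{\cM}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fm}{\mathfrak{m}}

\title{\textbf{On Stable Intersections for Conservative Horseshoes and the Lagrange and Markov Dynamical Spectra of Geodesic Flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We consider horseshoes of Hausdorff dimension greater than one of smooth area-preserving surface diffeomorphisms. We show that the stable and unstable Cantor sets have stable intersections as soon as two periodic orbits have different normalized Birkhoff invariants. This is the conclusion of the Moreira--Yoccoz theorem, with an explicit condition in place of a perturbation. For an explicit residual class of negatively curved surfaces, we deduce that the Lagrange and Markov spectra of typical functions, and of the height function, contain intervals as soon as the orbits staying below a given level form a set of dimension greater than two. The value two is optimal.
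\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Lagrange spectrum} $\cL$ is the set of finite values of
$$k(\alpha)=\limsup_{q\to\infty}\big(q\,\mathrm{dist}(q\alpha,\mathbb Z)\big)^{-1},\qquad \alpha\in\re\setminus\mathbb Q,$$
and the \emph{Markov spectrum} $\cM\supset\cL$ is its analogue for the minima of indefinite binary quadratic forms. Both contain a half-line, by a theorem of Hall, and Freiman located its origin (see \cite{CF}). Moreira \cite{M} proved that the Hausdorff dimension of $\cL\cap(-\infty,t)$ goes continuously from $0$ to $1$, and asked whether intervals appear as soon as it reaches $1$. Intervals below Hall's half-line were found only recently \cite{Int}.

Perron's formula presents the two spectra as extreme values of a function along orbits, and this makes sense for any flow $\phi$. Given an invariant set $\Gamma$ and a real function $f$, the \emph{dynamical spectra} are
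$$\cM(\phi,\Gamma,f)=\Big\{\sup_{s\in\re}f(\phi^s y):y\in\Gamma\Big\},\qquad
\cL(\phi,\Gamma,f)=\Big\{\limsup_{s\to+\infty}f(\phi^s y):y\in\Gamma\Big\}.$$
We omit $\Gamma$ when it is the whole phase space.

These spectra were shown to contain intervals for typical horseshoes of dimension greater than one in \cite{MR1}, and for typical three-dimensional Anosov flows in \cite{R}. Moreira and Roma\~na \cite{MR2} obtained the same for typical negatively curved surfaces. For generic conservative horseshoes, Lima and Moreira \cite{LM} answered the analogue of Moreira's question. For geodesic flows, the part of the spectra of dimension less than one was studied in \cite{CMR}.

The intervals in these works come from the theorem of Moreira and Yoccoz \cite{MY1,MY2}: a generic pair of regular Cantor sets whose dimensions add up to more than one has stable intersections. Its proof is by a random perturbation, and it does not tell whether a given pair has this property. For geodesic flows the perturbation must moreover be realized by a metric. To make room for it, \cite{MR2} starts from a basic set of dimension close to $3$, while the natural threshold is $2$.

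Without perturbation, weaker conclusions are known at the threshold. Hochman and Shmerkin \cite{HS} computed the dimension of sums of Cantor sets under a non-resonance condition. Algom, Rodriguez Hertz and Wang \cite{ARW} proved that the sum has positive measure for nonlinear Cantor sets of class $C^2$. The Cantor sets of a conservative horseshoe are in general only of class $C^{1+\alpha}$, the obstruction being the Anosov cocycle \cite{A1,HK}. Leclerc \cite{Le} used this obstruction to prove Fourier decay. None of these results produces an interval.

\medskip
\noindent\textbf{Question:} Can one read from the periodic orbits of a given conservative horseshoe of dimension greater than one that it has stable intersections?
\medskip

We show that two periodic orbits are enough.

\subsection{Statement of the Main Results}

Let $\varphi$ be a $C^\infty$ surface diffeomorphism preserving an area form $\omega$. At a hyperbolic point $z$ of period $n$ there are coordinates in which $\omega=du\wedge dv$ and
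$$\varphi^n(u,v)=\big(\lambda u(1+a\,uv),\ \lambda^{-1}v(1-a\,uv)\big)+O(|(u,v)|^4),\qquad|\lambda|>1.$$
The number $a$ is the \emph{Birkhoff invariant} of the orbit. We call
$$\beta(z)=a/\log|\lambda|$$
its \emph{normalized Birkhoff invariant}. It depends only on the $3$-jet of $\varphi^n$ at $z$.

Let $K_1,K_2$ be $C^{1+\alpha}$ regular Cantor sets and let $f$ be a $C^1$ function near $K_1\times K_2$. We say that $t$ is a \emph{stable value} of $f$ if $\tilde t\in\tilde f(\tilde K_1\times\tilde K_2)$ whenever $\tilde t$ is close to $t$, $\tilde f$ is $C^1$-close to $f$, and $\tilde K_i$ is $C^{1+\alpha}$-close to $K_i$ as a regular Cantor set. For $f=x_1-x_2$ this gives a stable intersection of $K_1$ and $K_2+t$. We write $HD$ for Hausdorff dimension.

\begin{T}\label{T1}
For $i=1,2$, let $\Lambda_i$ be a horseshoe of a $C^\infty$ area-preserving surface diffeomorphism, and let $K_i$ be its unstable Cantor set, or the part of it in an interval of its construction. Assume that
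$$HD(K_1)+HD(K_2)>1,$$
that $\beta$ is not identically zero on $\Lambda_1$, and that $\beta$ is not constant on $\Lambda_2$. Let $f$ be a $C^1$ function whose two partial derivatives do not vanish on $K_1\times K_2$. Then the stable values of $f$ are dense in $f(K_1\times K_2)$, and the other points of $f(K_1\times K_2)$ form a set of Hausdorff dimension less than one.
\end{T}

Passing to the inverse map exchanges the two Cantor sets of a horseshoe and changes the sign of $\beta$. Thus we obtain:

\begin{Co}\label{C1}
Let $\Lambda$ be a horseshoe of a $C^\infty$ area-preserving diffeomorphism with $HD(\Lambda)>1$. If two periodic orbits of $\Lambda$ have different normalized Birkhoff invariants, then $K^u$ and $K^s+t$ have stable intersection for a dense set of $t\in K^u-K^s$, whose complement in $K^u-K^s$ has Hausdorff dimension less than one.
\end{Co}

This is the ``property $V$'' that \cite{MR1,R,MR2} obtain by perturbation.

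Now let $M$ be a complete surface of finite area, with a $C^\infty$ metric whose curvature lies between two negative constants. Let $\phi$ be the geodesic flow on the unit tangent bundle $SM$, and $\pi\colon SM\to M$ the projection. A \emph{basic set} will be a compact, transitive, locally maximal invariant set other than a single orbit or all of $SM$. The invariant $\beta$ of a closed geodesic is that of its Poincar\'e map. We consider the condition
\begin{center}
(B)\quad $\beta$ is not constant on any basic set $\Gamma$ with $HD(\Gamma)>2$.
\end{center}
It holds if geometrically distinct closed geodesics have distinct invariants. This is the case for a residual set of metrics, since the $3$-jet of the Poincar\'e map of one closed geodesic can be perturbed without affecting another \cite{KT}.

\begin{T}\label{T2}
Assume \emph{(B)}. There are residual sets $\mathcal H\subset C^2(SM,\re)$ and $\widetilde{\mathcal H}\subset C^2(M,\re)$, in the Whitney topology, with the following property. Let $f\in\mathcal H$, or $f=F\circ\pi$ with $F\in\widetilde{\mathcal H}$, or $f=h_e\circ\pi$, where $h_e$ is the height function of an end of $M$. Then
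$$\mathrm{int}\,\cL(\phi,\Gamma,f)\neq\emptyset\quad\text{and}\quad\mathrm{int}\,\cM(\phi,\Gamma,f)\ne\emptyset$$
for every basic set $\Gamma$ with $HD(\Gamma)>2$.
\end{T}

The last result locates the first intervals. Let $\Omega_t$ be the set of points of $SM$ whose whole orbit lies in $\{f\le t\}$.

\begin{T}\label{T3}
In the setting of Theorem \ref{T2}, assume that the sets $\{f\le t\}$ are compact.
\begin{enumerate}
\item[\emph{(a)}] If $HD(\Omega_t)<2$, then $HD\big(\cM(\phi,f)\cap(-\infty,t]\big)<1$.
\item[\emph{(b)}] If $HD(\Omega_t)>2$, then $\mathrm{int}\big(\cL(\phi,f)\cap(-\infty,t')\big)\ne\emptyset$ for every $t'>t$.
\end{enumerate}
\end{T}

The compactness assumption holds if $M$ is closed, and for the height function if $M$ has one cusp. Theorem \ref{T1} does not cover dissipative horseshoes, nor the case where $\beta$ is constant on both horseshoes, which includes constant curvature. Theorem \ref{T3} says nothing when $HD(\Omega_t)=2$.

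The proof of Theorem \ref{T1} uses neither random perturbations nor Marstrand's theorem. Let $\nu$ be the image under $f$ of the product of the Hausdorff measures of two suitable Cantor subsets. We prove that if $\nu$ grows at most almost linearly around a point over many consecutive scales, then it is almost uniform at the next scale. This condition reproduces itself and is open, so it gives stable values. By compactness, it reduces to a rigidity theorem for measures on a space of magnified configurations.

The rigidity theorem is proved by following two nearby points until they drift apart in a prescribed direction. This idea is due to Ratner \cite{Ra}, and was developed by Benoist and Quint \cite{BQ}; our invariant measures resemble those studied by Sarig \cite{Sa}. Magnifying a slice of maximal dimension is Furstenberg's method (see \cite{W}). Here the drift is produced by the Anosov cocycle, and the hypothesis on $\beta$ prevents the contributions of the two Cantor sets from cancelling.

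The paper is organized as follows. Section \ref{S2} introduces affine coordinates and an expansion of the holonomies, proved in the Appendix. In Section \ref{S3} we choose two sub-horseshoes. Section \ref{S4} contains the rigidity theorem, and Section \ref{S5} the proof of Theorem \ref{T1}. In Section \ref{S6} we construct the typical functions and treat the height function. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S7}.

\section{Preliminaries}\label{S2}

A \emph{horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set. We use an adapted metric and the standard theory in \cite{PT}. In particular, holonomies are $C^{1+\alpha}$, and a horseshoe is locally the image of $K^u\times K^s$ under a $C^1$ chart. In the conservative case, $K^u$ and $K^s$ have the same dimension.

\subsection{Affine Coordinates}

Let $\Lambda$ be a horseshoe of a $C^\infty$ map $\varphi$ preserving $\omega$. Its unstable leaves have smooth parametrizations $\gamma^u_z\colon E^u_z\to W^u(z)$, tangent to the identity at $0$, such that $\varphi\circ\gamma^u_z=\gamma^u_{\varphi z}\circ D\varphi$. Two parametrizations of the same leaf differ by an affine map \cite{KL}. Define $\gamma^s_z$ in the same way.

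Let $\Theta\subset\Lambda$ be a horseshoe for an iterate $\varphi^n$, of unstable dimension $d$. The space
$$X(\Theta)=\{(z,e):z\in\Theta,\ e\in E^u_z\setminus\{0\}\}/D\varphi^n$$
is compact. For $p=[z,e]$, let $e^*\in E^s_z$ satisfy $\omega(e,e^*)=1$, and put
$$K_p=\{x\in\re:\gamma^u_z(xe)\in\Theta\}.$$
Thus $K_p$ is an unbounded magnification of the unstable Cantor set. Let $\mu_p$ be the $d$-dimensional Hausdorff measure on $K_p$. Uniformly in $p$, in $x\in K_p$ and in $r>0$, we have $\mu_p([x-r,x+r])\asymp r^d$.

There are three ways to move $p$.
\begin{itemize}
\item For $\lambda\neq0$, put $a_\lambda p=[z,e/\lambda]$. Then $K_{a_\lambda p}=\lambda K_p$.
\item For $x\in K_p$, let $u_xp$ be the point $\gamma^u_z(xe)$ with the vector $\frac{d}{dx}\gamma^u_z(xe)$. Then $K_{u_xp}=K_p-x$.
\item If $\gamma_z^s(\delta e^*)\in\Theta$, let $v_\delta p$ be this point with the unstable vector $\tilde e$ such that $\omega(\tilde e,\frac d{d\delta}\gamma^s_z(\delta e^*))=1$.
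\end{itemize}
They satisfy
$$u_xu_y=u_{x+y},\quad v_\delta v_{\delta'}=v_{\delta+\delta'},\quad a_\lambda u_x=u_{\lambda x}a_\lambda,\quad a_\lambda v_\delta=v_{\delta/\lambda}a_\lambda.$$
By the local product structure, every point near $p$ is $u_xa_\lambda v_\delta p$ for unique small values of $x$, $\lambda-1$ and $\delta$, uniformly in $p$. We call these the \emph{local coordinates} at $p$.

\subsection{The Anosov Cocycle}

If $x\in K_p$ and $|x\delta|$ is small, the stable leaf of $u_xp$ meets the unstable leaf of $v_\delta p$ at a point of $\Theta$. Let $h(x)=h_{p,\delta}(x)\in K_{v_\delta p}$ be its coordinate. Given $A\colon\Lambda\to\re$ and $p=[z,e]$, define $G_p\colon(0,\infty)\to\re$ by $G_p(1)=0$ and
$$G_p(R')-G_p(R)=\sum_{j\,:\ 1/R'<|D\varphi^je|\le 1/R}A(\varphi^jz)\qquad(R<R').$$

\begin{Le}\label{Lhol}
There are a H\"older function $A$, whose sum along each periodic orbit is the Birkhoff invariant, and a constant $C_0\geq1$, both depending only on $\varphi$ and $\Lambda$, such that
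\begin{equation}\label{hol}
\big|h(x)-x+\delta x^2\big(G_p(1/|\delta|)-G_p(R)\big)\big|\le C_0|\delta|x^2
\end{equation}
whenever $|x\delta|$ is small and $R/8\le|x|\le8R$. Moreover,
\begin{equation}\label{hol2}
h'(x)=1+O(|x\delta|^\alpha),\qquad u_{h(x)}v_\delta p=a_{h'(x)}v_{\delta'}u_xp\quad\text{with }\delta'=O(\delta).
\end{equation}
\end{Le}

The function $A$ is the Anosov cocycle of \cite{HK}. Since it is bounded and H\"older,
\begin{equation}\label{G}
|G_p(R)-G_p(R')|\le C\big(1+|\log (R/R')|\big),\qquad |G_{a_\kappa v_\delta p}(R)-G_p(R)|\le C,
\end{equation}
where the second bound holds for $\frac12\le\kappa\le2$ and $1\le R\le 2/|\delta|$. By \eqref{hol2}, the integral $\int H(u_xp,x)\,d\mu_p(x)$ is continuous in $p$ for every continuous $H$ with compact support.

\section{Construction of the Sub-horseshoes}\label{S3}

From here to the end of Section \ref{S5} we assume the hypotheses of Theorem \ref{T1}. Let $C_0$ be the larger of the two constants given by Lemma \ref{Lhol}, and put
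$$\gamma=\frac{HD(K_1)+HD(K_2)-1}{2},\qquad\ep_0=\frac{\gamma^2}{1000},\qquad\zeta=\frac{\gamma^2\ep_0}{256}.$$
For $\Delta\in\re^2$ we write $\|\Delta\|=|\Delta_1|+|\Delta_2|$. The next lemma is the only place where the hypotheses on $\beta$ are used.

\begin{Le}\label{Lsub}
There are horseshoes $\Theta_i\subset\Lambda_i$, conjugate to full shifts under iterates of the two maps, whose unstable dimensions satisfy $D:=d_1+d_2\ge1+\gamma$, and which have the following property. If $w$ is large, then for all $p_i\in X(\Theta_i)$, $Q\in\re$, $\Delta\in\re^2$ and $k\ge0$, at most $\zeta w$ integers $j\in[k,k+w)$ satisfy
\begin{equation}\label{small}
\big|Q-\Delta_1G_{p_1}(2^j)-\Delta_2G_{p_2}(2^j)\big|<2C_0\|\Delta\|.
\end{equation}
\end{Le}

\begin{proof}
On either horseshoe let $J=\log\|D\varphi|_{E^u}\|$. For an invariant probability $m$, put
$$\beta(m)=\frac{\int A\,dm}{\int J\,dm},\qquad\dim m=\frac{h(m)}{\int J\,dm}.$$
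Define $d(s)$ by the vanishing of the pressure of $sA-d(s)J$, and let $m_s$ be the equilibrium state. Then $d(0)$ is the unstable dimension, $\beta(m_s)=d'(s)$ and $\dim m_s=d(s)-sd'(s)$. If $\beta$ is not constant on periodic orbits, then $A$ is not cohomologous to a multiple of $J$, and $d(s)$ is strictly convex.

Fix $N\ge4/\zeta$. We can therefore choose an ergodic measure on $\Lambda_1$ with value $\beta_0\ne0$, and $N$ ergodic measures on $\Lambda_2$ with distinct values $\beta_1,\dots,\beta_N$, each with dimension within $\gamma/4$ of that of the corresponding $K_i$. The vectors $(\beta_0,\beta_l)$ are pairwise non-parallel. So there is $c>0$ such that, for every $\Delta$,
\begin{equation}\label{slopes}
|\Delta_1\beta_0+\Delta_2\beta_l|\ge c\|\Delta\|\quad\text{for all }l\in\{1,\dots,N\}\text{ with at most one exception.}
\end{equation}

Code each horseshoe by a Markov partition and fix a symbol. Let $\ep$ be small and $\ell$ large. By the theorems of Birkhoff and Shannon--McMillan--Breiman, for each chosen measure $m$ there are at least $e^{(\dim m-\ep)\ell}$ words of a common length with the following properties. They start with the fixed symbol and can be followed by it. The sum of $J$ along each word is within $\ep\ell$ of $\ell$. All partial sums of $A-\beta(m)J$ are bounded by $\ep\ell$.

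Let $\Theta_1$ consist of all concatenations of the words chosen in $\Lambda_1$. Let $\Theta_2$ consist of all concatenations of blocks $w_1w_2\cdots w_N$, where $w_l$ is a word for the $l$-th measure. For small $\ep$ we have $D\ge1+\gamma$.

On any interval of length $2\ell$, the function $\tau\mapsto G_{p_1}(e^\tau)$ is within $O(\ep\ell)$ of an affine function of slope $\beta_0$. For $p_2$, the line is divided into intervals of length about $\ell$, of cyclically repeating types $l$. On an interval of type $l$, the function $G_{p_2}(e^\tau)$ is within $O(\ep\ell)$ of an affine function of slope $\beta_l$. By \eqref{slopes}, on the intervals of all types but one, \eqref{small} confines $\tau=j\log2$ to a set of diameter $O((\ep\ell+C_0)/c)$. This is less than $\ell/N$ if $\ep$ is small and $\ell$ is large. So in a long window the proportion of such $j$ is at most $4/N\le\zeta$.
\end{proof}

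\section{Rigidity of Invariant Measures}\label{S4}

Put $X_i=X(\Theta_i)$ and $Y=X_1\times X_2\times\re$. The sets $Y_R=\{|t|\le R\}$ are compact. For $q=(p_1,p_2,t)$, let $\mu_q=\mu_{p_1}\times\mu_{p_2}$, and for $x\in K_{p_1}\times K_{p_2}$ put
$$q+x=(u_{x_1}p_1,\,u_{x_2}p_2,\,t+x_1+x_2).$$

\begin{Defi}
A Radon measure $m$ on $Y$ is \emph{invariant} if
\begin{equation}\label{inv}
\text{the measure }dm(q)\,d\mu_q(x)\text{ is preserved by }(q,x)\mapsto(q+x,-x).
\end{equation}
\end{Defi}

Consider the strips $S_q(R,W)=\{x:|x_1|\le R,\ q+x\in Y_W\}$ and their maximal growth rate,
$$N(R)=\sup_q\mu_q(S_q(R,1)),\qquad\sigma=\limsup_{R\to\infty}\frac{\log N(R)}{\log R}.$$
The square $[-R,R]^2$ has mass $\asymp R^D$ and is covered by $O(R)$ strips. Hence $\sigma\ge D-1\ge\gamma$. The goal of this section is the following proposition.

\begin{Pro}\label{Prig}
Let $m$ be an invariant measure such that $m(Y_R)\le CR^\theta$ for all $R\ge1$, where $\theta\le D-\sigma+\ep_0$. Then $m$ is invariant under the translations of the coordinate $t$.
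\end{Pro}

We argue by contradiction, and keep the same notation until the end of the section.

\subsection{Conditional Measures}

Disintegrate $m=\int m_\xi\,d\bar m(\xi)$ over $\xi=(p_1,p_2)$, where $m_\xi$ is a measure on $\re$ with $\int e^{-|t|}dm_\xi=1$. For $q=(\xi,t)$, let $\fm_q$ be the translate of $m_\xi$ by $-t$, normalized in the same way. The map in \eqref{inv} acts by translations on the $t$-lines. So, by uniqueness of disintegration,
\begin{equation}\label{leaf}
\fm_{q+x}=\fm_q\quad\text{for $m$-almost every $q$ and $\mu_q$-almost every $x$.}
\end{equation}

The translations that multiply $m_\xi$ by a constant form a closed subgroup of $\re$. If it is $\re$ for almost every $\xi$, then the $m_\xi$ have exponential densities. The polynomial bound on $m(Y_R)$ forces these densities to be constant, which is the conclusion of the proposition.

Hence there are $\ep\in(0,\frac14)$ and a set of $\xi$ of positive measure for which
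\begin{equation}\label{stab}
\text{no translation of size in $(0,2\ep]$ multiplies $m_\xi$ by a constant.}
\end{equation}
By \eqref{leaf}, the restriction of $m$ to this set is still invariant. We may thus assume \eqref{stab} for almost every $\xi$.

Fix $W\ge1$ with $m(Y_W)>0$ and $m(\{|t|=W\})=0$. Let $\Pb$ be the normalized restriction of $m$ to $Y_W$, with expectation $\E$. Put
$$n_q(R)=\mu_q(S_q(R,W)),$$
which is positive for $\Pb$-almost every $q$.

\subsection{Good Blocks of Scales}

\begin{Le}\label{Lmass}
Let $R\ge W+1$ and $T\ge1$.
\begin{enumerate}
\item[\emph{(i)}] $\Pb\big(n_q(R)\le aR^{\sigma-\ep_0}\big)\le Ca$ for every $a>0$.
\item[\emph{(ii)}] For every Borel set $B\subset Y_{W+1}$,
$$\E\left[\frac{\mu_q\{x:|x_1|\le TR,\ q+x\in B\}}{n_q(R)}\right]\le\min\{\lceil2T\rceil,\,CN(T+1)\}\,\frac{m(B)}{m(Y_W)}.$$
\end{enumerate}
\end{Le}

\begin{proof}
(i) Let $E\subset Y_W$ be the event in question. Apply \eqref{inv} to the pairs $(q,x)$ with $q\in E$ and $|x_1|,|x_2|\le R/2$. For any point $\hat q$, the set of such $x$ with $\hat q+x\in E$ lies in the strip of length $R$ of any one of its elements, so it has mass at most $aR^{\sigma-\ep_0}$. Therefore
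$$cR^D\,m(E)\le aR^{\sigma-\ep_0}\,m(Y_{W+R})\le CaR^D.$$

(ii) By \eqref{inv}, the expectation equals
$$\frac1{m(Y_W)}\int_B\int_{S_q(TR,W)}\frac{d\mu_q(x)}{n_{q+x}(R)}\,dm(q).$$
Cover $[-TR,TR]$ by $\lceil2T\rceil$ intervals of length $R$. The points whose first coordinate lies in a given interval contribute at most $1$ to the inner integral. For each interval that contributes, take a square of side $R$ centered at a corresponding point of the strip. These squares have mass $\asymp R^D$ and bounded overlap. They lie in $S_q((T+1)R,2R)$, whose mass is at most $CR^DN(T+1)$ by scaling. So there are at most $CN(T+1)$ of them.
\end{proof}

Fix a large integer $w$. A \emph{block} is a set of integers $[k,k+w)$ with $2^k\ge W+1$. Put $c_1=(2^{\sigma/4}-1)/4$. By Lusin's theorem there are compact sets $L\subset Y_{W+1}$, with $m(Y_{W+1}\setminus L)$ as small as we wish, on which \eqref{leaf} and \eqref{stab} hold and $q\mapsto\fm_q$ is continuous.

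\begin{Defi}
A point $q\in Y_W$ is \emph{good} for the block $[k,k+w)$ if
\begin{enumerate}
\item[\emph{(G1)}] $n_q(2^{j+1})\ge2^{\sigma/4}n_q(2^j)$ for at least $2\zeta w$ integers $j$ in the block;
\item[\emph{(G2)}] $\mu_q\{x\in S_q(2^{k+w+3},W+1):q+x\notin L\}\le c_1n_q(2^k)$.
\end{enumerate}
Otherwise it is \emph{bad} for the block.
\end{Defi}

By Lemma \ref{Lmass}(ii) and Markov's inequality, we can fix $L$ so that $\Pb(L)\ge\frac9{10}$ and, for each block, (G2) fails with probability at most $\ep_0$.

\begin{Le}\label{Lgood}
Let $w$ be large and fix $k_0$. If $b$ is large, the probability of being bad, averaged over the $b$ consecutive blocks starting at $k_0$, is at most $8\ep_0/\gamma$.
\end{Le}

\begin{proof}
Put $r_j=\log_2(n_q(2^{j+1})/n_q(2^j))\ge0$, and let $Z$ be the sum of the $r_j$ over a block. By Lemma \ref{Lmass}(ii),
$$\E\,2^{r_j}\le4,\qquad\E\,2^Z\le2^{(\sigma+\ep_0)w}.$$
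Hence $\E\,r_j^2\le8$ and $\E(Z-(\sigma+\ep_0)w)^+\le2$.

By Lemma \ref{Lmass}(i), $\E\log_2n_q(2^k)\ge(\sigma-\ep_0)k-C$. So the average of $\E Z$ over the blocks is at least $(\sigma-\ep_0)w-o(1)$ as $b\to\infty$. The average of $\E((\sigma+\ep_0)w-Z)^+$ is then at most $3\ep_0w$, and the average of $\Pb(Z<\sigma w/2)$ is at most $6\ep_0/\sigma$.

On each block, $\sum r_j^2\le8w/\ep_0$ with probability at least $1-\ep_0$. If this holds and $Z\ge\sigma w/2$, the terms $r_j\ge\sigma/4$ add up to at least $\sigma w/4$. By the Cauchy--Schwarz inequality there are at least $\sigma^2\ep_0w/128\ge2\zeta w$ of them, which is (G1). The total probability of failure is at most $6\ep_0/\sigma+2\ep_0\le8\ep_0/\gamma$ on average.
\end{proof}

\subsection{The Drift of Two Nearby Points}

A \emph{$\rho$-cell} with center $(o_1,o_2,t_0)$ is the set of points
$$q=(u_{y_1}a_\lambda b_1,\ u_{y_2}a_\lambda b_2,\ t),\qquad b_1=a_sv_{\delta_1}o_1,\quad b_2=v_{\delta_2}o_2,$$
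with $|y_i|,|\delta_i|,|\lambda-1|,|s-1|,|t-t_0|<\rho$. Finitely many $\rho$-cells cover $Y_W$. For $x\in K_{b_1}\times K_{b_2}$ put
$$q[x]=q+(\lambda x-y)=\big(a_\lambda u_{x_1}b_1,\ a_\lambda u_{x_2}b_2,\ t-y_1-y_2+\lambda(x_1+x_2)\big).$$
If $\tilde q$ lies in the same cell, then $\tilde b_1=a_\kappa v_{\Delta_1}b_1$ and $\tilde b_2=v_{\Delta_2}b_2$, where
$$\kappa=\tilde s/s,\qquad\Delta_1=(\tilde\delta_1-\delta_1)/s,\qquad\Delta_2=\tilde\delta_2-\delta_2.$$
We measure the distance between the two points at the scale $2^j$ by
$$g_j(q,\tilde q)=2^j|\kappa-1|+4^j\big(|Q_j|+\|\Delta\|\big),\qquad
Q_j=\sum_{i=1,2}\Delta_i\big(G_{b_i}(1/|\Delta_i|)-G_{b_i}(2^j)\big),$$
where a term with $\Delta_i=0$ is zero. By \eqref{G}, $|Q_{j+1}-Q_j|\le C\|\Delta\|$. We claim that
\begin{equation}\label{gprop}
C^{-1}g_j\le g_{j+1}\le Cg_j,\qquad g_j(\tilde q,q)\le Cg_j(q,\tilde q)\quad\text{if }g_j(q,\tilde q)\le1.
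\end{equation}
The first statement is clear. Exchanging the points replaces $(\kappa,\Delta_1,\Delta_2)$ by $(1/\kappa,-\Delta_1/\kappa,-\Delta_2)$. By \eqref{G}, it replaces $Q_j$ by $-Q_j+O(\|\Delta\|)+O(|\kappa-1|\,j4^{-j})$, which gives the second.

The \emph{$g_j$-diameter} of a subset of a cell is the supremum of $g_j$ over its ordered pairs.

\begin{Le}\label{Lsplit}
Let $w$ be large and $0<\varrho\le1$. A subset of a cell with $g_k$-diameter at most $\varrho$ is a union of at most $2^{8w}$ sets with $g_{k+w}$-diameter at most $\varrho$. Also, for each $k$, a cell is a finite union of sets with $g_k$-diameter at most $\varrho$.
\end{Le}

\begin{proof}
Put $\ell=C'4^{k+w}/\varrho$, where $C'$ is a large constant. Divide the set into $O(2^{5w})$ parts on which $\delta_1$ and $\delta_2$ vary by at most $1/\ell$, and $s$ by at most $2^{k+w}/\ell$. In one part fix a point $q^*$, and put
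$$B_i=G_{b_i^*}(\ell)-G_{b_i^*}(2^{k+w}),\qquad H=B_1\delta_1/s^*+B_2\delta_2.$$
We have $B_i=O(\log\ell)$, and $|\Delta_i|\,|\log(\ell|\Delta_i|)|=O(1/\ell)$. So \eqref{G} gives, for any two points of this part,
$$Q_{k+w}=B_1\Delta_1+B_2\Delta_2+O(1/\ell)=H(\tilde q)-H(q)+O(1/\ell).$$
On the other hand, $|Q_{k+w}|\le|Q_k|+Cw\|\Delta\|\le Cw\varrho4^{-k}$. We can thus divide the part into $O(w4^w)$ sets on which $H$ varies by at most $1/\ell$. On each of them $g_{k+w}\le C4^{k+w}/\ell\le\varrho$. The number of sets is $O(w2^{7w})\le2^{8w}$.

The last assertion follows by making $\delta_1,\delta_2$ and $s$ vary little.
\end{proof}

The next lemma says that points do not separate during a block for which they are good.

\begin{Le}\label{Lgap}
Let $w$ be large. There are $\varrho,\rho>0$ and $k_0$ with the following property. Let $q,\tilde q\in L$ lie in the same $\rho$-cell and be good for a block $[k,k+w)$ with $k\ge k_0$. If $\{q,\tilde q\}$ has $g_k$-diameter at most $\varrho$, then it has $g_{k+w}$-diameter at most $\varrho$.
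\end{Le}

\begin{proof}
Take $\varrho=\ep C^{-w-1}$ with $C$ large. If the lemma fails, there is a sequence of counterexamples with $\rho\to0$ and $k\to\infty$, and $o(1)$ will refer to this sequence. By \eqref{gprop} there is $\eta>0$, independent of the pair, such that
\begin{equation}\label{range}
\eta\le g_j\le\ep/C
\end{equation}
for all $j$ in the block and for both orders of the two points. We choose the order so that $n_{\tilde q}(2^k)\le n_q(2^k)$.

\medskip
\noindent\emph{The displacement.} Let $j$ be in the block, and let $q[x]\in Y_W$ with $2^{j-1}\le|x_1|\le2^{j+2}$. Then $x_2=-x_1+O(1)$. Put
$$h_i=h_{b_i,\Delta_i},\qquad\tilde x=(\kappa h_1(x_1),h_2(x_2)).$$
By \eqref{hol2}, the $X_1\times X_2$ coordinates of $q[x]$ and $\tilde q[\tilde x]$ are at distance $o(1)$. Also, the map $q[x]\mapsto\tilde q[\tilde x]$ distorts the measures $\mu_q,\mu_{\tilde q}$ by a factor of at most $2$. The $t$-coordinates of the two points differ by $\tilde\lambda\psi(x)+o(1)$, where
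$$\psi(x)=\kappa h_1(x_1)+h_2(x_2)-x_1-x_2.$$

We use \eqref{hol} with $R=2^j$. Since $\|\Delta\|\le4^{-j}$, we have $h_i(x_i)-x_i=O(j)$. Replacing $\kappa$ by $1$ in front of $h_1(x_1)-x_1$, and $x_2^2$ by $x_1^2$, costs $O(j2^{-j})$. Hence
\begin{equation}\label{psi}
\psi(x)=(\kappa-1)x_1-x_1^2\big(Q_j+\vartheta\|\Delta\|\big)+o(1),\qquad|\vartheta|\le C_0.
\end{equation}

Call $j$ \emph{exceptional} if
$$|Q_j|<2C_0\|\Delta\|\qquad\text{or}\qquad\tfrac1{12}|\kappa-1|<2^j|Q_j|<8|\kappa-1|.$$
By Lemma \ref{Lsub}, the first case occurs at most $\zeta w$ times in the block. If $j<j'$ are both in the second case and not in the first, then
$$2^{j'-j}\le96\,|Q_j|/|Q_{j'}|\le C(1+j'-j),$$
so $j'-j$ is bounded. As $w$ is large, fewer than $2\zeta w$ scales are exceptional.

If $j$ is not exceptional, one of the two main terms of \eqref{psi} is at least twice as large as the other, and $|\psi(x)|\asymp g_j$. By \eqref{range}, the difference of the two $t$-coordinates then has size in $[c\eta,2\ep]$, for a constant $c>0$.

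\medskip
\noindent\emph{Returning to $L$.} By (G1) there is a non-exceptional $j$ for which the set $S_q(2^{j+1},W)\setminus S_q(2^j,W)$ has mass at least $4c_1n_q(2^k)$. The corresponding points are of the form $q[x]$ considered above.

By (G2) for $q$, those with $q[x]\notin L$ have mass at most $c_1n_q(2^k)$. By (G2) for $\tilde q$, those with $\tilde q[\tilde x]\notin L$ have mass at most $2c_1n_{\tilde q}(2^k)\le2c_1n_q(2^k)$. In view of \eqref{leaf}, we can therefore choose $x$ such that
$$q[x],\ \tilde q[\tilde x]\in L,\qquad\fm_{q[x]}=\fm_q,\qquad\fm_{\tilde q[\tilde x]}=\fm_{\tilde q}.$$

Pass to a subsequence along which the four points converge in $L$. The points $q$ and $\tilde q$ have the same limit. The other two limits are $(\xi,t)$ and $(\xi,t+u)$, with $c\eta\le|u|\le2\ep$. By continuity on $L$, we get $\fm_{(\xi,t)}=\fm_{(\xi,t+u)}$. This contradicts \eqref{stab}.
\end{proof}

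\begin{proof}[\textbf{Proof of Proposition \ref{Prig}}]
Fix $w\ge10/\gamma$ large enough for the previous lemmas, then $L$, and then $\varrho,\rho,k_0$. We may take $\rho$ as small as we wish. Let $b$ be large and $k=k_0+bw$.

Let $E$ be the set of $q\in L\cap Y_W$ such that $n_q(2^k)\ge2^{\sigma k/2}$ and $q$ is bad for at most $16\ep_0b/\gamma$ of the $b$ blocks starting at $k_0$. By Lemmas \ref{Lmass}(i) and \ref{Lgood}, $\Pb(E)\ge\frac14$.

Divide $E$ into a bounded number of subsets of cells, with $g_{k_0}$-diameter at most $\varrho$. Divide further according to the set of bad blocks, for which there are at most $2^b$ possibilities. Then go through the blocks in order, using Lemma \ref{Lgap} at a good block and Lemma \ref{Lsplit} at a bad one. This covers $E$ by at most
$$C\,2^b\,2^{128\ep_0bw/\gamma}\le C\,2^{\gamma k/4}$$
Borel sets $E'\subset E$, each with $g_k$-diameter at most $\varrho$.

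\medskip
\noindent\textbf{Claim:} If $q$ and $\tilde q=q+x$ both belong to $E'$ and $|x_1|\le2^{k+1}$, then $|x_1|\le1$.

\medskip
\noindent Indeed, putting $x'=(x_1+y_1-\tilde y_1)/\lambda$, we have
$$u_{x'}b_1=a_{\kappa\tilde\lambda/\lambda}\,v_{\Delta_1}b_1,\qquad|\Delta_1|\le4^{-k}.$$
Apply $a_{c2^{-k}}$, with $c$ a small constant. Both the unstable and the stable parameter become small. The uniqueness of local coordinates gives $x'=0$, which proves the claim.

By the claim, $\mu_q\{x:|x_1|\le2^k,\ q+x\in E'\}\le C$ for every $q$. So \eqref{inv} gives
$$2^{\sigma k/2}\,m(E')\le\int_{E'}n_q(2^k)\,dm=\int_{Y_W}\mu_q\{x:|x_1|\le2^k,\ q+x\in E'\}\,dm\le C\,m(Y_W).$$
Thus $\frac14\le\Pb(E)\le C\,2^{\gamma k/4-\sigma k/2}$. Since $\sigma\ge\gamma$, this is false for large $k$.
\end{proof}

\section{Getting the Stable Intersections}\label{S5}

Fix $o_i\in X_i$. Let $K_i^0\subset K_{o_i}$ be the compact open set of the points that have the same past as $o_i$ in the coding of $\Theta_i$. Let $\mu$ be the restriction of $\mu_{o_1}\times\mu_{o_2}$ to $K^0=K_1^0\times K_2^0$. For $F\colon K^0\to\re$ we write $\nu_F=F_*\mu$. The intervals $B(t,r)=[t-r,t+r]$ are closed.

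\begin{Defi}
A continuous function $F\colon K^0\to\re$ is \emph{$\eta$-affine at the scale $r$} if there are Borel functions $\alpha_1,\alpha_2$ on $K^0$, with $|\alpha_i|\ge\eta^{-2}$, such that
$$\Big|F(\tilde x)-F(x)-r\sum_i\alpha_i(x)(\tilde x_i-x_i)\Big|\le\eta r
\quad\text{whenever}\quad\max_i|\alpha_i(x)(\tilde x_i-x_i)|\le\eta^{-1}.$$
We say that $(F,t,r)$ is \emph{$(\theta,I)$-regular} if $\nu_F(B(t,r))>0$ and
$$\nu_F(B(t,2^jr))\le16\cdot2^{j\theta}\,\nu_F(B(t,r))\qquad(1\le j\le I).$$
\end{Defi}

\subsection{Magnification}

\begin{Le}\label{Llim}
Let $0<\theta\le D-\sigma+\ep_0$. Suppose that $F_k$ is $\eta_k$-affine at the scale $r_k$ and that $(F_k,t_k,r_k)$ is $(\theta,I_k)$-regular, with $\eta_k\to0$ and $I_k\to\infty$. Then $\theta\ge1$ and
$$\frac{\nu_{F_k}(B(t_k,r_k/2))}{\nu_{F_k}(B(t_k,r_k))}\longrightarrow\frac12.$$
\end{Le}

\begin{proof}
Define $\Phi_k\colon K^0\to Y$ by
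$$\Phi_k(x)=\big(a_{\alpha_1(x)}u_{x_1}o_1,\ a_{\alpha_2(x)}u_{x_2}o_2,\ (F_k(x)-t_k)/r_k\big).$$
Let $m_k=c_k(\Phi_k)_*\mu$, with $c_k$ chosen so that $m_k(Y_1)=1$. Every subsequence has a further subsequence converging vaguely to a non-zero measure $m$ with $m(Y_R)\le CR^\theta$. We show that $m$ is invariant.

Consider pairs $x,\tilde x\in K^0$ for which $y=(\alpha_i(x)(\tilde x_i-x_i))_{i=1,2}$ stays bounded. We first check that $\alpha_i(\tilde x)/\alpha_i(x)\to1$ uniformly. Let $\bar\alpha$ be the larger of the moduli of these two numbers. Since $K_i^0$ is uniformly perfect, we can move the $i$-th coordinate of $\tilde x$ by an amount $\asymp1/\bar\alpha$ inside $K_i^0$. The resulting increment of $F_k/r_k$ is given by each of the two slopes, up to $O(\eta_k)$. So their ratio is $1+O(\eta_k)$. It follows that $\Phi_k(\tilde x)$ is at distance $o(1)$ from $\Phi_k(x)+y$.

Let $H$ be continuous with compact support. Since $K_i^0$ is compact and open in $K_{o_i}$, and $|\alpha_i|\to\infty$, for large $k$ we have
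$$\iint H(q,y)\,d\mu_q(y)\,dm_k(q)=c_k\iint H(\Phi_k(x),y)\,|\alpha_1(x)|^{d_1}|\alpha_2(x)|^{d_2}\,d\mu(\tilde x)\,d\mu(x).$$
Exchanging $x$ and $\tilde x$ replaces $H(q,y)$ by $H(q+y,-y)$, with an error $o(1)$. In the limit we get \eqref{inv}.

By Proposition \ref{Prig}, the projection of $m$ to $\re$ is a positive multiple of Lebesgue measure. Both assertions follow.
\end{proof}

\begin{Le}\label{Lsigma}
We have $\sigma=D-1$.
\end{Le}

\begin{proof}
Let $0<\ep\le\ep_0/2$ and $\theta=D-\sigma+2\ep$, which is positive since $\sigma\le d_1$. There are arbitrarily large $R$ for which some strip $S_q(R,1)$ has mass at least $R^{\sigma-\ep}$. Center it at one of its points and contract it by $a_{1/R}$.

A bounded part of any $K_{p_i}$ is covered by a bounded number of images $\iota_i(K_i^0)$, where the maps $\iota_i$ are holonomies, uniformly $C^{1+\alpha}$ and with $|\iota_i'|\asymp1$. So, for some $F=\iota_1(x_1)+\iota_2(x_2)$ and some $t$,
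$$\nu_F(B(t,1/R))\ge cR^{\sigma-\ep-D}=cR^{\ep-\theta}.$$
Choose $r\ge1/R$ maximizing $r^{-\theta}\nu_F(B(t,r))$. The maximum is at least $cR^\ep$, so $r\to0$ as $R\to\infty$. Hence $F$ is $o(1)$-affine at the scale $r$. By maximality, $(F,t,r)$ is $(\theta,I)$-regular for every $I$. Lemma \ref{Llim} gives $\theta\ge1$. Letting $\ep\to0$, we get $\sigma\le D-1$.
\end{proof}

From now on $\theta=1+\ep_0$. By Lemma \ref{Lsigma}, this value is allowed in Lemma \ref{Llim}.

\begin{Pro}\label{Pind}
There are $\eta>0$ and $I$ with the following property. If $F$ is $\eta$-affine at all scales $r\le r_0$, and $(F,t,r)$ is $(\theta,I)$-regular for one $r\le r_0$, then $t\in F(K^0)$.
\end{Pro}

\begin{proof}
Since $2^{-\theta}<\frac12$, Lemma \ref{Llim} provides $\eta$ and $I$ such that
$$\nu_F(B(t,r))\le2^\theta\,\nu_F(B(t,r/2))$$
whenever $F$ is $\eta$-affine at the scale $r$ and $(F,t,r)$ is $(\theta,I)$-regular. This inequality shows that $(F,t,r/2)$ is again $(\theta,I)$-regular. By induction, all the intervals $B(t,2^{-n}r)$ have positive measure. So $t$ belongs to the compact set $F(K^0)$.
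\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $z\in K_1\times K_2$ and let $\rho$ be small. By transitivity, there are embeddings $\iota_i\colon K_i^0\to K_i$ whose images lie within $\rho$ of $z_i$, obtained by composing a holonomy with an inverse branch. They satisfy $|\iota_i'|\asymp\rho$, and $\log|\iota_i'|$ is uniformly H\"older.

Let $\tilde K_i$ be $C^{1+\alpha}$-close to $K_i$, with conjugacy $\chi_i\colon K_i\to\tilde K_i$, and let $\tilde f$ be $C^1$-close to $f$. Put
$$F(x)=\rho^{-1}f(\iota_1x_1,\iota_2x_2),\qquad\tilde F(x)=\rho^{-1}\tilde f(\chi_1\iota_1x_1,\chi_2\iota_2x_2).$$

\noindent\textbf{Claim:} There is $r_0>0$, independent of $z$ and $\rho$, such that $\tilde F$ is $\eta$-affine at all scales $r\le r_0$ if the perturbation is small enough.

\medskip
\noindent Rescale the inverse branches of $K_i$ and $\tilde K_i$ so that their images have length one. Corresponding branches are then $C^1$-close, uniformly over all words. Indeed, the first few maps applied are close, and the remaining ones act on a tiny interval, where their total distortion is small. Hence, on every interval of the construction, $\chi_i$ is close to an affine map relative to the size of the image.

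Given $x$ and $r$, choose intervals of the construction $J_i\ni\iota_ix_i$ whose images under $\chi_i$ have length $\asymp C\rho r/\eta$, with $C$ large. Since $\chi_i$ is close to the identity, $|J_i|/\rho$ is as small as we wish when $r_0$ is small. On $\iota_1^{-1}J_1\times\iota_2^{-1}J_2$, each of the maps that define $\tilde F$ is then close to an affine map. So $\tilde F$ is within $\eta r/2$ of an affine function there. Write its slopes as $r\alpha_i$, so that $|\alpha_i|\asymp C\rho/(\eta|J_i|)\ge\eta^{-2}$. The gaps adjacent to $J_i$ have length at least a constant times $|J_i|$. Hence, for large $C$, the product above contains all the points required by the definition. This proves the claim.

\medskip
The measure $\nu_F$ has a fixed mass and a support of bounded diameter. So for every small $r_1$ there is $t$ with $\nu_F(B(t,r_1))\ge cr_1$. Choose $r_*\ge r_1$ maximizing $r^{-\theta}\nu_F(B(t,r))$. Then $r_*^\theta\le Cr_1^{\ep_0}$, and we can fix $r_1$, independently of $z$ and $\rho$, so that $2r_*\le r_0$.

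Suppose that $|\tilde t-t|+\|\tilde F-F\|_\infty\le r_1$. Then $\nu_{\tilde F}(B(\tilde t,2r_*))\ge\nu_F(B(t,r_*))>0$, and for all $j\ge1$,
$$\nu_{\tilde F}(B(\tilde t,2^{j+1}r_*))\le\nu_F(B(t,2^{j+2}r_*))\le2^{(j+2)\theta}\nu_F(B(t,r_*))\le16\cdot2^{j\theta}\,\nu_{\tilde F}(B(\tilde t,2r_*)).$$
By Proposition \ref{Pind}, $\tilde t\in\tilde F(K^0)$.

We have shown that, for every $z$ and every small $\rho$, there is an interval of stable values of length $r_1\rho$ within distance $C\rho$ of $f(z)$. So the stable values are dense in $f(K_1\times K_2)$. The remaining values form a uniformly porous set, which has dimension less than one. \qed

\section{Typical Functions and the Height Function}\label{S6}

We now turn to the geodesic flow. A basic set $\Gamma$ has a smooth cross-section $\Sigma$ such that $\Gamma\cap\Sigma$ is a horseshoe for the return map. This map is area-preserving, and $HD(\Gamma)=HD(\Gamma\cap\Sigma)+1$ (see \cite[Section 3]{MR2}).

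\begin{Defi}
A locally Lipschitz function $f$ on $SM$ is \emph{admissible} if:
\begin{enumerate}
\item[\emph{(A1)}] for every basic set $\Gamma$, the maximum points of $f|_\Gamma$ lie in finitely many compact $C^1$ curves;
\item[\emph{(A2)}] if an orbit $O$ is homoclinic to a closed orbit and $f|_O$ attains its supremum at $y$, then near $y$ the function $f$ is the maximum of finitely many $C^2$ functions. Each of them has at $y$ a non-degenerate maximum along the flow, and non-zero derivatives along $E^s$ and $E^u$.
\end{enumerate}
\end{Defi}

Recall that $d\pi$ maps both $E^s$ and $E^u$ onto the normal line of the geodesic, because stable and unstable Jacobi fields do not vanish.

\subsection{Construction of the Typical Functions}

\begin{Le}\label{Ltyp}
The function $f$ is admissible for a residual set of $f\in C^2(SM,\re)$, and $F\circ\pi$ is admissible for a residual set of $F\in C^2(M,\re)$.
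\end{Le}

\begin{proof}
There are countably many basic sets, since they are locally maximal, and countably many homoclinic orbits.

On a compact set, the functions whose set of maximum points has diameter less than $1/n$ form an open set. It is dense, as one sees by adding a small bump with a unique maximum at one of these points. So a generic $f$ has a unique maximum point on each $\Gamma$, and a generic $F$ has a unique maximum point on each $\pi(\Gamma)$. In the second case the maximum points of $F\circ\pi$ lie in one fiber. This gives (A1).

Fix a compact segment of a homoclinic orbit. For an open and dense set of $f$, the restriction to the segment has only non-degenerate critical points, at which $df$ does not vanish on $E^s$ or on $E^u$. For an open and dense set of $F$, the restriction to the geodesic segment has only non-degenerate critical points, and $dF\ne0$ along the segment. At a critical point, $dF$ is then non-zero on the normal line. This gives (A2).
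\end{proof}

\subsection{The Height Function}

Let $\gamma_e$ be a ray representing an end $e$. We use the sign for which the height
$$h_e(x)=\lim_{s\to\infty}\big(s-d(x,\gamma_e(s))\big)$$
increases along the ray. On the universal cover, $h_e=\sup_kb_k$, where the $b_k$ are the Busemann functions of the lifts of the cusp, with the same sign. On a compact set only finitely many of them exceed a given constant (see \cite{PP}). Each $b_k$ is of class $C^2$, has unit gradient, and has negative Hessian in the direction of its horocycles \cite{HI}.

\begin{Le}\label{Lheight}
The function $h_e\circ\pi$ is admissible, for every metric under consideration.
\end{Le}

\begin{proof}
Suppose that $h_e\circ\pi$ attains its supremum along an orbit at $y$. Near $y$ it is the maximum of the finitely many $b_k\circ\pi$ that equal it at $y$. Each of these has a maximum along the orbit at $y$, so $y$ is tangent to a horocycle of $b_k$. The maximum is therefore non-degenerate, and $db_k$ is non-zero on the normal line. This is (A2).

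If $y$ is a maximum point on $\Gamma$, the level of this horocycle is $\max_\Gamma h_e\circ\pi$. By compactness, $y$ is a unit tangent vector to one of finitely many compact arcs of horocycles. This is (A1).
\end{proof}

\section{The Final Proofs}\label{S7}

We use the following fact from \cite[Lemma 4.6]{R}, also stated in \cite[Section 4.2]{MR2}. Given a horseshoe of the return map and finitely many compact $C^1$ curves in $\Sigma$, there are sub-horseshoes disjoint from the curves whose stable Cantor sets have dimension arbitrarily close to that of the original one. The passage from Cantor sets to spectra follows the scheme of \cite{MR1}.

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
By Lemmas \ref{Ltyp} and \ref{Lheight}, we may assume that $f$ is admissible. By (A1) and the fact above, there is a basic set $\Gamma'\subset\Gamma$ with
$$HD(\Gamma')>2,\qquad\max_{\Gamma'}f<\max_\Gamma f.$$
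The orbits homoclinic to a given closed orbit of $\Gamma'$ are dense in $\Gamma$. Choose one of them, $O$, with $\sup_Of>\max_{\Gamma'}f$. By (A2), this supremum is attained at finitely many points.

Fix $y_0\in O\cap\Sigma$ and a large $n$. Let $P$ be the set of points of $\Gamma\cap\Sigma$ whose itinerary agrees with that of $y_0$ on $[-n,n]$, and is continued on both sides by itineraries of $\Gamma'$. In a $C^1$ chart adapted to $E^u$ and $E^s$, the set $P$ is a product $K_1\times K_2$ of pieces of the unstable and stable Cantor sets of $\Gamma'$.

Outside a fixed time interval, the orbits of the points of $P$ stay close to $\Gamma'$, where $f$ is smaller than $\sup_Of$. Inside it they stay close to $O$. By (A2) and the implicit function theorem,
$$\sup_sf(\phi^sy)=\max\{F_1(y),\dots,F_l(y)\}\qquad(y\in P),$$
where the $F_i$ are $C^1$ functions with non-vanishing partial derivatives. The closed sets on which a given $F_i$ is the largest cover $P$, so one of them contains a product of smaller pieces. By (B), Theorem \ref{T1} applies to this product. Hence the Markov values of the points of $P$ contain an interval.

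These numbers are also Lagrange values. Given $y\in P$, concatenate longer and longer central words of its itinerary, joined by words of $\Gamma'$. This gives a point of $\Gamma$ whose $\omega$-limit set contains the orbit of $y$ and otherwise lies in $\Gamma'$. Its Lagrange value is $\sup_sf(\phi^sy)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
(a) Choose a finite union $\Sigma$ of transverse discs and $T>0$ such that every orbit segment of length $T$ in the compact set $\Omega_t$ meets $\Sigma$. A Markov value at most $t$ is attained by $f$ at a point of $\Omega_t$, as the maximum along its orbit. So it lies in the image of $\Omega_t\cap\Sigma$ under the Lipschitz function $y\mapsto\max_{0\le s\le T}f(\phi^sy)$. This image has dimension at most $HD(\Omega_t)-1<1$.

(b) By Theorem \ref{T2}, it is enough to find a basic set $\Gamma\subset\{f<t'\}$ with $HD(\Gamma)>2$. If $\Omega_t=SM$, such a set exists by \cite[Corollary 5]{R}. So assume that $\Omega_t\ne SM$.

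A proper compact invariant set meets each transversal in a totally disconnected set. Otherwise, iterating a non-trivial connected subset and taking limits, we would find in it a whole weak stable or weak unstable leaf, and these leaves are dense. Thus we can choose $\Sigma$ with boundary disjoint from $\Omega_t$. Then $\Omega_t\cap\Sigma$ is a zero-dimensional hyperbolic set of the return map.

By a theorem of Anosov \cite{A2}, every neighborhood of a zero-dimensional hyperbolic set contains a locally maximal hyperbolic set containing it. Take such a set $\Xi$, whose orbits lie in $\{f<t'\}$ and do not fill $SM$. It is again zero-dimensional, and it has finitely many transitive pieces. Let $d$ be the largest of their unstable dimensions, which is also the largest of their stable dimensions. Each point of $\Xi$ is asymptotic to one piece in the past and to one piece in the future, so $HD(\Xi)\le2d$. Since $HD(\Xi)\ge HD(\Omega_t)-1>1$, one of the pieces is a horseshoe of dimension greater than one. Its suspension is the required basic set.
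\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{Lhol}}

The computation is a version of the normal form argument of \cite{HK}.

\subsection{Normal Forms}

Choose unit vectors $e_z\in E^u_z$ depending H\"older continuously on $z\in\Lambda$. Take smooth charts $(u,v)$ centered at $z$ in which $(u,0)$ is $\gamma^u_z(ue_z)$ and $(0,v)$ is $\gamma^s_z(ve_z^*)$. Let $J(u,v)$ be the density of $\omega$, so that $J(0,0)=1$.

The change $(u,v)\mapsto(uJ(0,v),vJ(u,0))$ makes the density equal to $1$ on both axes. Replacing then $v$ by the integral of the new density from $(u,0)$ to $(u,v)$ makes it equal to $1$ everywhere. Both changes fix the axes pointwise. The charts can be taken H\"older in $z$ and uniformly bounded in every $C^k$ norm. By interpolation they are H\"older in $z$ in every $C^k$ norm.

In these charts $\varphi=(f_1,f_2)$ preserves the axes and is linear on them, with multipliers $\lambda_z$ and $\lambda_z^{-1}$. As the Jacobian is $1$, we get $\partial_uf_1(0,v)=\lambda_z$ and $\partial_vf_2(u,0)=\lambda_z^{-1}$. Hence
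\begin{equation}\label{nf}
f_1=\lambda_zu\big(1+uv\,(A(z)+O(|u|+|v|))\big),\qquad f_2=\lambda_z^{-1}v\big(1+O(uv)\big),
\end{equation}
for a H\"older function $A$. Composing along a periodic orbit shows that the sum of $A$ is the Birkhoff invariant.

\subsection{The Holonomy}

Let $p=[z,e]$ and write $D\varphi^je=L_je_{\varphi^jz}$. Let $j_-$ and $j_+$ be the first and last times at which both $|xL_j|$ and $|\delta/L_j|$ are below a small constant. Then $n=j_+-j_-=O(\log(1/|x\delta|))$.

Consider the point of the unstable leaf of $v_\delta p$ with coordinate $h(x)$. Write its $j$-th iterate, in the chart at $\varphi^jz$, as $(L_jU_j,\,V_j/L_j)$. Holonomies are bi-Lipschitz, so $U_j\asymp x$ and $V_j\asymp\delta$ for $j_-\le j\le j_+$.

At time $j_+$ this point lies on the local stable manifold of $(xL_{j_+},0)$. Its second coordinate is $O(|x\delta|)$, and $|xL_{j_+}|\asymp1$. Therefore
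$$U_{j_+}=x(1+O(x\delta)).$$
At time $j_-$ it lies on the local unstable manifold of $(0,\delta/L_{j_-})$, at the affine parameter $h(x)L_{j_-}=O(|x\delta|)$. By the definition of $v_\delta$, the derivative of $u$ with respect to this parameter is $1$ on the stable axis. Since $|\delta/L_{j_-}|\asymp1$,
$$U_{j_-}=h(x)(1+O(x\delta)),\qquad V_{j_-}=\delta(1+O(x\delta)).$$

By \eqref{nf}, each step multiplies $U_j$ and $V_j$ by $1+O(x\delta)$. So $U_jV_j=x\delta(1+O(nx\delta))$. More precisely,
$$U_{j+1}=U_j\Big(1+U_jV_j\big(A(\varphi^jz)+O(|xL_j|+|\delta/L_j|)\big)\Big).$$
The terms $|xL_j|+|\delta/L_j|$ have a bounded sum, and $n^2|x\delta|$ is bounded. Multiplying over $j$, we obtain
$$x=h(x)\Big(1+x\delta\sum_{j_-\le j<j_+}A(\varphi^jz)+O(x\delta)\Big).$$
The sum equals $G_p(1/|\delta|)-G_p(R)+O(1)$, which proves \eqref{hol}.

In particular $h'(0)=1$. At time $j_-$ the holonomy is uniformly $C^{1+\alpha}$ and acts on an interval of length $O(|x\delta|)$. So $h'(x)=1+O(|x\delta|^\alpha)$. Finally, the point with coordinate $h(x)$ is the base point of $v_{\delta'}u_xp$ for some $\delta'=O(\delta)$. The holonomy based at $u_xp$ has derivative $1$ in the coordinate of $v_{\delta'}u_xp$, and derivative $h'(x)$ in the coordinate of $u_{h(x)}v_\delta p$. This gives \eqref{hol2}. \qed

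\begin{thebibliography}{MR2}

\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem[A1]{A1} D. V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds with negative curvature}, Proc. Steklov Inst. Math. 90 (1967).

\bibitem[A2]{A2} D. V. Anosov, \emph{Extension of zero-dimensional hyperbolic sets to locally maximal ones}, Sb. Math. 201 (2010), 935--946.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[CMR]{CMR} A. Cerqueira, C. G. Moreira and S. Roma\~na, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra II}, arXiv:1711.03851.

\bibitem[CF]{CF} T. W. Cusick and M. E. Flahive, \emph{The Markoff and Lagrange Spectra}, Amer. Math. Soc., 1989.

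\bibitem[HI]{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977).

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[HK]{HK} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

\bibitem[Int]{Int} \emph{Intervals in the Lagrange and Markov spectra}, preprint, arXiv:2612.39774.

\bibitem[KL]{KL} A. Katok and J. Lewis, \emph{Local rigidity for certain groups of toral automorphisms}, Israel J. Math. 75 (1991).

\bibitem[KT]{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972).

\bibitem[Le]{Le} G. Leclerc, \emph{Fourier decay of equilibrium states and the Fibonacci Hamiltonian}, arXiv:2507.23731.

\bibitem[LM]{LM} D. Lima and C. G. Moreira, \emph{Phase transitions on the Markov and Lagrange dynamical spectra}, arXiv:1801.04636.

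\bibitem[M]{M} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).

\bibitem[MR1]{MR1} C. G. Moreira and S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem[MR2]{MR2} C. G. Moreira and S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra for geodesic flows in surfaces with negative curvature}, arXiv:1505.05178.

\bibitem[MY1]{MY1} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem[MY2]{MY2} C. G. Moreira and J.-C. Yoccoz, \emph{Tangences homoclines stables pour des ensembles hyperboliques de grande dimension fractale}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[PT]{PT} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge Univ. Press, 1993.

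\bibitem[PP]{PP} J. Parkkonen and F. Paulin, \emph{Prescribing the behaviour of geodesics in negative curvature}, Geom. Topol. 14 (2010).

\bibitem[Ra]{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem[R]{R} S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra for Anosov flows in dimension 3}, Qual. Theory Dyn. Syst. 21 (2022).

\bibitem[Sa]{Sa} O. Sarig, \emph{Invariant Radon measures for horocycle flows on Abelian covers}, Invent. Math. 157 (2004).

\bibitem[W]{W} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

\end{thebibliography}
\end{document}
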